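\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{application}[theorem]{Application}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\Fb}{\overline{\FF}_p}
\newcommand{\CA}{\mathcal A}
\newcommand{\CM}{\mathcal M}
\newcommand{\CY}{\mathcal Y}
\newcommand{\hh}{\mathfrak h}
\newcommand{\ord}{\mathrm{ord}}
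\newcommand{\sss}{\mathrm{ss}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cl}{cl}

\title[Isogeny leaves and Jacobians]{Isogeny leaves and abelian varieties isogenous to Jacobians in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study when the reduction modulo $p$ of a subvariety $Z$ of the Siegel modular variety meets every isogeny class with a given Newton polygon.
For $Z$ Hodge generic, for every prime $p$, and for every non-supersingular Newton polygon, we prove that this happens as soon as the codimension of $Z$ is at most the dimension of Oort's isogeny leaves. This bound is sharp.
The main step is to show that the class of an isogeny leaf is a multiple of a single Schubert class.

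As an application, we find eleven Newton polygons, in dimensions $4$, $5$ and $6$, for which every abelian variety is isogenous to the Jacobians of infinitely many smooth curves.
This answers the question of Katz and Oort on every non-supersingular Newton polygon stratum where a dimension count predicts that the Torelli locus meets the isogeny leaves.

\medskip
\noindent MSC2020 classifications: primary 11G10, 14G35, 14K10; secondary 05E05, 14C17, 14H40, 14K02
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Let $\CA_g$ be the moduli space of principally polarized abelian varieties of dimension $g$.
Given a subvariety $Z$ of $\CA_g$ and an abelian variety $A$, one can ask whether $A$ is isogenous to a member of $Z$.
In characteristic $0$, an isogeny class is a countable subset of $\CA_g$, and there is no geometric reason for it to meet $Z$.

In characteristic $p$, isogenies vary in continuous families.
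The stratum $W_\xi$ of $\CA_g$ with Newton polygon $\xi$ is covered by complete subvarieties, Oort's \emph{isogeny leaves}, each of which lies in one isogeny class.
Viewing $\xi$ as a convex function on $[0,2g]$, their dimension is
\[
i(\xi)=\sum_{j=1}^{g}\bigl(2\xi(j)-\lceil \xi(j)\rceil\bigr).
\]
When $\codim Z\le i(\xi)$, a dimension count suggests that $Z$ meets every isogeny class in $W_\xi$.
The count alone is not enough. For example, the locus $\CA_1\times\CA_{g-1}$ has codimension $g-1$ and contains no simple abelian variety, while $i(\xi)$ can be close to $g^2/4$ for a simple abelian variety.

In this paper, we prove that the dimension count is correct, at every prime, for the reduction of any Hodge generic subvariety.
To do this, we study the class of an isogeny leaf.
We construct a correspondence which preserves isogeny classes, and we show that its eigenvectors in the tautological ring are the Schur $Q$-functions, with distinct eigenvalues.
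This forces the class of a leaf to be a multiple of one Schubert class.
Its intersection number with $Z$ is then a Chern number of the Hodge bundle on $Z$, whose sign can be found in characteristic $0$.

\subsection{Comparison with earlier results}

The following question goes back to Katz and Oort; see \cite{CO12}.

\begin{question}\label{Qmain}
Let $k$ be an algebraically closed field and let $g\ge 4$. Is every abelian variety of dimension $g$ over $k$ isogenous to a Jacobian?
\end{question}

The answer is negative for $k=\Qb$, by work of Chai--Oort \cite{CO12}, Tsimerman \cite{Ts} and Masser--Zannier \cite{MZ}.
It is negative for $k=\overline{\FF_p(t)}$ by work of Shankar--Tsimerman \cite{ST21}.
For $k=\Fb$, Shankar and Tsimerman \cite{ST18} conjecture that the answer is positive when $g=4$.
We give a positive answer on certain Newton polygon strata when $g=4,5,6$.
We do not answer Question~\ref{Qmain} in full. In particular, our method says nothing about abelian varieties of $p$-rank $g$ or $g-1$, for which $i(\xi)=0$.

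When $Z$ is an ample divisor, it meets every complete curve. This classical observation is used, for instance, in Oort's work on hyperelliptic supersingular curves \cite{Oo91}.
It accounts for the codimension one case of Theorem~\ref{TintroB} below.

The supersingular stratum consists of a single isogeny class, and there the question is whether supersingular curves exist; see \cite{KHS} for $g=4$ and \cite{UY} for results on the size of the supersingular locus in large genus.
We exclude this stratum throughout.
Its cycle class was found by van der Geer and Harashita \cite{GH}, and the classes of the $p$-rank and Ekedahl--Oort strata were studied in \cite{vdG,EG}.
Theorem~\ref{TintroA} is a counterpart of the result of \cite{GH} for the isogeny leaves in all the other strata.
The idea of measuring a cycle on $\CA_g$ by integrals involving $\lambda_g$ is that of the tautological projection of \cite{CMOP}.

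Over $\CC$, Baldi--Klingler--Ullmo \cite{BKU}, Eterovi\'c--Scanlon \cite{ES} and Khelifa--Urbanik \cite{KU} study intersections with special subvarieties which are predicted by a dimension count.
Theorem~\ref{TintroB} is a statement of the same kind for isogeny leaves.
The proof of Proposition~\ref{Ppositive} uses the Ax--Schanuel theorem in the same way as \cite{ES,KU}, and it uses invariant forms as in Tayou--Tholozan \cite{TT}.

\subsection{Outline of main results}

Section~\ref{Sprelim} contains background on leaves, Schur $Q$-functions and tautological classes.
In Section~\ref{Scorr}, we construct the isogeny correspondence and compute its effect on the Chern classes of the Hodge bundle $E$.

The first main result is proved in Section~\ref{Sleaf}. It relies on a calculation with $Q$-functions which is carried out in Section~\ref{Somega}.
Let $V_0\subset \CA_g$ be the locus of $p$-rank $0$.

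\begin{theorem}[See Theorem~\ref{Tclass}]\label{TintroA}
Let $\xi$ be a non-supersingular symmetric Newton polygon of height $2g$.
There is a strict partition $\nu$ with the following property.
For each isogeny leaf $L\subset W_\xi$, there is a constant $\kappa>0$ such that
\[
\int_L\alpha=\kappa\int_{V_0}\alpha\cdot Q_\nu(E)
\]
for all algebraic classes $\alpha$ of codimension $i(\xi)$ on $\CA_g$.
\end{theorem}

The second main result is proved in Section~\ref{Sgeneric}.
An irreducible subvariety of $\CA_g\otimes\Qb$ is \emph{Hodge generic} if it is not contained in any proper special subvariety.

\begin{theorem}[Special case of Theorem~\ref{Tmain}]\label{TintroB}
Let $Z$ be an irreducible, locally closed, Hodge generic subvariety of $\CA_g\otimes\Qb$. Let $p$ be any prime and fix a place of $\Qb$ above $p$.
Let $A$ be a non-supersingular abelian variety of dimension $g$ over $\Fb$, with Newton polygon $\xi$.
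If $\codim Z\le i(\xi)$, then $A$ is isogenous to the reduction of an abelian variety in $Z(\Qb)$.
\end{theorem}

Theorem~\ref{Tmain} applies over every algebraically closed field of characteristic $p$.
In that generality, the bound $i(\xi)$ is optimal for every $\xi$ and every $p$; see Section~\ref{Ssharp}.

\subsection{Applications}

In Section~\ref{Sapp}, we apply these results to Jacobians and Prym varieties. The notation for Newton polygons is explained in Section~\ref{SNP}.

\begin{application}[Corollary~\ref{Cjac}]
Let $A$ be a non-supersingular abelian variety of dimension $g$ over an algebraically closed field of characteristic $p>0$. Suppose that one of the following holds:
\begin{enumerate}
\item $g=4$ and the $p$-rank of $A$ is at most $2$;
\item $g=5$ and $A$ has Newton polygon $\ord\oplus\sss^4$, $(1/3,2/3)\oplus\sss^2$ or $(2/5,3/5)$;
\item $g=6$ and $A$ has Newton polygon $\ord\oplus\sss^5$, $(1/3,2/3)\oplus\sss^3$ or $(2/5,3/5)\oplus\sss$.
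\end{enumerate}
Then $A$ is isogenous to the Jacobians of infinitely many pairwise non-isomorphic smooth curves.
In case (2), the curves can be chosen to have gonality at most $3$.
\end{application}

\section{Notations and Preliminaries}\label{Sprelim}

Throughout, $g\ge2$, the field $k$ is algebraically closed of characteristic $p>0$, and $\ell\ne p$ is a prime.

\subsection{Newton polygons}\label{SNP}

We regard a symmetric Newton polygon $\xi$ of height $2g$ as a convex piecewise linear function on $[0,2g]$, with $\xi(0)=0$ and $\xi(2g)=g$.
The polygons of an ordinary and of a supersingular elliptic curve are denoted by $\ord$ and $\sss$.
For coprime $s,t$ with $0<s<t/2$, the symbol $(s/t,1-s/t)$ stands for the polygon of height $2t$ with these two slopes.
The operation $\oplus$ and exponents correspond to products of abelian varieties. Set
\begin{equation}\label{Edim}
c(\xi)=\sum_{j=1}^g\bigl(j-2\xi(j)\bigr),\qquad i(\xi)=\sum_{j=1}^g\bigl(2\xi(j)-\lceil\xi(j)\rceil\bigr).
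\end{equation}
Note that $i(\ord\oplus\xi)=i(\xi)$.

\subsection{Moduli spaces and cohomology}

We view $\CA_g$ as a stack over $\ZZ$ and fix a smooth toroidal compactification $\overline{\CA}_g$ as in \cite{FC}.
Write $\CA$ and $\overline{\CA}$ for their fibers over $k$.
Let $E$ be the Hodge bundle on $\overline{\CA}_g$ and let $\lambda_j=c_j(E)$.

Cohomology is \'etale cohomology with coefficients in $\Qb_\ell$. We ignore Tate twists and fix an isomorphism $\Qb_\ell\simeq\CC$.
The stack $\CA$ and its coarse space have the same cohomology and the same subvarieties.
For a complete subvariety $L\subset\CA$ of dimension $d$, we write $\int_L$ for the resulting linear form on $H^{2d}(\CA)$.
A cycle $Z$ of codimension $e$ on $\CA$ has a class $\cl(Z)\in H^{2e}(\CA)$, which vanishes on the complement of the support of $Z$.

\begin{definition}
A class in $H^m(\CA)$ is \emph{pure} if it is the restriction of a class in $H^m(\overline{\CA})$. It is \emph{tautological} if it is a polynomial in $\lambda_1,\dots,\lambda_g$.
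\end{definition}

The pure classes form a ring, which contains the tautological classes and all cycle classes.

\subsection{Central leaves and isogeny leaves}

Let $W_\xi\subset\CA$ be the reduced locally closed locus where the Newton polygon equals $\xi$.
A \emph{central leaf} is an irreducible component of the locus where the polarized $p$-divisible group has a given geometric isomorphism type.

\begin{theorem}[Oort, Chai--Oort]\label{TOort}
Suppose $\xi$ is not supersingular.
\begin{enumerate}
\item The stratum $W_\xi$ is irreducible of dimension $c(\xi)+i(\xi)$.
\item A central leaf in $W_\xi$ is smooth, closed in $W_\xi$, stable under prime-to-$p$ Hecke correspondences, and of dimension $c(\xi)$. It contains no complete curve.
\item There are varieties $T$ and $J$ over $k$ and a finite surjective morphism $\Phi$ from $T\times J$ to the coarse space of $W_\xi$, with the following properties. For $u\in J(k)$, the image of $T\times\{u\}$ is a central leaf. For $t\in T(k)$, the image of $\{t\}\times J$ is complete, and its $k$-points represent mutually isogenous abelian varieties.
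\end{enumerate}
\end{theorem}

The dimensions are computed in \cite{Oo01b,Oo09}, and the irreducibility of strata and of leaves is proved in \cite{CO11}.
A central leaf lies in an Ekedahl--Oort stratum, which is quasi-affine by \cite{Oo01a}.
The remaining statements are in \cite{Oo04}; see Theorem~5.3 there for the morphism $\Phi$.
The subvarieties $\Phi(\{t\}\times J)$ are the \emph{isogeny leaves} in $W_\xi$.

\begin{lemma}\label{Lleaves}
Suppose $\xi$ is not supersingular.
A complete irreducible subvariety of $W_\xi$ has dimension at most $i(\xi)$, with equality if and only if it is an isogeny leaf.
If $L$ and $L'$ are isogeny leaves in $W_\xi$, then $\int_{L'}$ is a positive rational multiple of $\int_L$ on $H^{2i(\xi)}(\CA)$.
\end{lemma}

\begin{proof}
By Theorem~\ref{TOort}, the variety $J$ is complete of dimension $i(\xi)$, and $T$ contains no complete curve.
If $L\subset W_\xi$ is complete and irreducible, then some irreducible component of $\Phi^{-1}(L)$ maps onto $L$. This component is complete, so it lies in a fiber $\{t\}\times J$. This proves the first assertion.
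For $\alpha\in H^{2i(\xi)}(\CA)$, the integral of $\Phi^*\alpha$ over $\{t\}\times J$ does not depend on $t$, because $T$ is connected. This proves the second.
\end{proof}

We also need the following theorem of Chai.

\begin{theorem}[{\cite[Section 4]{Ch}}]\label{TChai}
Let $N\ge3$ be prime to $p\ell$. Let $H$ be a smooth locally closed subscheme of the moduli scheme $\CA_{g,N}\otimes k$ with symplectic level $N$ structure, which is not contained in the supersingular locus.
Suppose that the Hecke correspondences given by $\Sp_{2g}(\QQ_\ell)$ preserve $H$ and act transitively on its components.
Then $H$ is irreducible and its geometric $\ell$-adic monodromy group is $\Sp_{2g}(\ZZ_\ell)$.
\end{theorem}

In this situation, the geometric generic fiber over $H$ has endomorphism ring $\ZZ$, and it is not isogenous to an abelian variety defined over $k$.

\subsection{Schur $Q$-functions}\label{SQ}

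Let $\Gamma=\QQ[u_1,u_3,u_5,\dots]$, graded by $\deg u_n=n$, and let $\Gamma_d$ be its part of degree $d$. The index $n$ of $u_n$ is always odd. Define
\[
q(z)=\sum_{j\ge0}q_jz^j=\exp\Bigl(\sum_{n\text{ odd}}\frac{u_nz^n}{n}\Bigr).
\]
Thus $q(z)q(-z)=1$. Define operators $\varphi_m$ on $\Gamma$, for $m\in\ZZ$, by
\[
\varphi(z)f=\sum_m(\varphi_mf)z^m=q(z)\,f(u_n-2z^{-n}).
\]
Here and below, the substitution is made in all the variables $u_n$ at once.
For a strict partition $\nu=(\nu_1>\dots>\nu_l>0)$, the \emph{Schur $Q$-function} is
\begin{equation}\label{EQ}
Q_\nu=\varphi_{\nu_1}\cdots\varphi_{\nu_l}(1).
\end{equation}
The $Q_\nu$ with $|\nu|=d$ form a basis of $\Gamma_d$, and $q_1^d$ has positive coefficients in this basis. See \cite[Section III.8]{Mac} and \cite{Ji}; our $u_n$ is twice the power sum $p_n$ of \cite{Mac}.

For a vector bundle $G$ and $f\in\Gamma$, let $f(G)$ be the class obtained by substituting $n!\ch_n(G)$ for $u_n$.
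If $c(G)c(G^\vee)=1$, then $q_j(G)=c_j(G)$ for all $j$.

Let $\LG$ be the Grassmannian of Lagrangian subspaces of $\CC^{2g}$ and let $\mathcal S$ be its tautological subbundle.
By a theorem of Pragacz \cite[Section 6]{Pr}, the classes $\sigma_\nu=Q_\nu(\mathcal S^\vee)$ with $\nu_1\le g$ are the Schubert classes, and $Q_\nu(\mathcal S^\vee)=0$ if $\nu_1>g$.
If the parts of $\nu$ are less than $g$, let $\nu^\vee$ be the strict partition whose parts form the complement of $\nu$ in $\{1,\dots,g-1\}$.
Then $\sigma_g\sigma_{\nu^\vee}=\sigma_{(g,\nu^\vee)}$, and this is the element of the Schubert basis which is Poincar\'e dual to $\sigma_\nu$.

\subsection{Tautological classes}\label{Staut}

We use the following facts from \cite{Mu,vdG,EG}.
The assignment $\sigma_j\mapsto\lambda_j$ identifies $H^*(\LG)$ with the subring of $H^*(\overline{\CA})$ generated by the $\lambda_j$, and it preserves degrees of top classes up to a positive constant.
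The same holds in characteristic $0$. In particular, $c(E)c(E^\vee)=1$.
The class $\lambda_g$ vanishes on $\CA$.
The $p$-rank $0$ locus $V_0\subset\CA$ is complete of pure codimension $g$, and its class on $\overline{\CA}$ is $v\lambda_g$ for some rational number $v>0$.
Combining these facts with Section~\ref{SQ} gives the next lemma.

\begin{lemma}\label{Ldual}
If $\nu_1\ge g$, then $Q_\nu(E)=0$ in $H^*(\CA)$.
If $\mu$ and $\nu$ are strict partitions of the same integer with all parts less than $g$, then $\int_{V_0}Q_\nu(E)\,Q_{\mu^\vee}(E)$ is positive for $\nu=\mu$ and is zero otherwise.
\end{lemma}

\section{An isogeny correspondence}\label{Scorr}

In this section, we attach to a family of principally polarized abelian varieties a second family, isogenous to the first, and we compare their Chern numbers.
Over the ordinary locus, the construction gives one of the pieces into which the Hecke correspondence at $p$ breaks up modulo $p$; compare \cite[Chapter VII]{FC}.
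We describe it as the zero locus of a section of a vector bundle, so that it has a class of the expected dimension over any base.

\subsection{Construction}

\begin{notation}\label{Ncorr}
Let $B$ be a projective variety of dimension $d$ over $k$, and let $X\to B$ be a principally polarized abelian scheme of relative dimension $g$.
Let $H=H^1_{\rm dR}(X/B)$, with its symplectic form and its Lagrangian subbundle $E$.
Write $\Fr$ for the absolute Frobenius.
The map $F\colon\Fr^*H\to H$ has kernel $\Fr^*E$, and its image $U$ is a Lagrangian subbundle.
We omit pullbacks from the notation.
\end{notation}

Let $P\to B$ be the bundle of lines $S\subset E$, and set $x=c_1(S)$.
On $P$, consider
\[
U_S=F(\Fr^*(S^\perp))\subset U.
\]
This is an isotropic subbundle of rank $g-1$, isomorphic to $\Fr^*(S^\perp/E)\simeq\Fr^*(E/S)^\vee$.
The rank $2$ bundle $U_S^\perp/U_S$ contains the line bundle $U/U_S\simeq\Fr^*S^\vee$, and the quotient is dual to this line bundle. So its Chern roots are $-px$ and $px$.

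Let $P'\to P$ be the bundle of lines in $U_S^\perp/U_S$.
It carries a Lagrangian subbundle $N\subset H$ containing $U_S$. Set $y=c_1(N/U_S)$.
The variety $P'$ has dimension $d+g$, and in its Grothendieck group
\begin{equation}\label{EHN}
[H/N]=[N^\vee]=[\Fr^*(E/S)]+[(N/U_S)^\vee].
\end{equation}

\begin{definition}
Let $Y\subset P'$ be the locus where $S\subset N$.
It is the zero scheme of a section of the rank $g$ bundle $S^\vee\otimes H/N$.
Let $[Y]^{\rm vir}\in{\rm CH}_d(Y)$ be the localized top Chern class of this section \cite[Section 14.1]{Fu}.
\end{definition}

The image of $[Y]^{\rm vir}$ in ${\rm CH}_d(P')$ is $c_g(S^\vee\otimes H/N)\cap[P']$.

\subsection{The Hodge bundle of the isogenous family}

For odd $n$, define a class on $P'$ by
\begin{equation}\label{Euprime}
u_n'=p^nu_n(E)-(p^n-1)x^n-(1-p^{-n})y^n.
\end{equation}
Let $Y^\perf$ be the perfection of $Y$. It has the same \'etale cohomology as $Y$.

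\begin{proposition}\label{Pisog}
There is a principally polarized abelian scheme $X'$ over $Y^\perf$, isogenous to the pullback of $X$, whose Hodge bundle $E'$ satisfies $u_n(E')=u_n'$ for all odd $n$.
\end{proposition}

\begin{proof}
Over a perfect ring $R$, the crystalline Dieudonn\'e functor is an anti-equivalence, compatible with duality, from $p$-divisible groups to finite projective $W(R)$-modules with semilinear operators $F,V$ satisfying $FV=VF=p$. This is a theorem of Gabber; see \cite[Theorem 6.4]{La}.
We apply it on affine open subsets of $Y^\perf$. The constructions below are canonical, so they glue.

Let $M$ be the Dieudonn\'e module of $X$. Then $M/pM=H$, $VM/pM=E$ and $FM/pM=U$.
On $Y$, we have $S\subset N$ and hence $U_S\subset N\subset S^\perp$.
Let $M_0\subset M'\subset M_1$ be the preimages in $M$ of these three subbundles.
They are projective $W(R)$-modules.
Since $M_1\supset VM$, the module $FM_1$ contains $pM$, and so
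\[
M_0=FM_1,\qquad VM_0=pM_1.
\]
In particular $FM'\subset M_0\subset M'$.
Since $N$ is Lagrangian, the lattice dual to $M'$ is $p^{-1}M'$.
As $V$ is adjoint to $F$, it follows that $VM'\subset M'$.

Thus $M'$ is the Dieudonn\'e module of a quotient $X'$ of $X$ by a finite locally free subgroup of $X[p]$.
The form $p^{-1}\langle\,,\,\rangle$ is perfect on $M'$, so $p$ times the polarization of $X$ descends to a principal polarization of $X'$.

The Hodge bundle $E'=VM'/pM'$ fits in an exact sequence
\[
0\to pM_1/pM'\to E'\to VM'/VM_0\to0.
\]
The first term is isomorphic to $S^\perp/N$, whose class is $[H/N]-[S^\vee]$.
The last term is a line bundle whose pullback under $\Fr$ is $M'/M_0=N/U_S$. Its first Chern class is therefore $y/p$.
By \eqref{EHN}, for odd $n$,
\[
u_n(E')=p^n(u_n(E)-x^n)-y^n+x^n+(y/p)^n=u_n'.\qedhere
\]
\end{proof}

\subsection{The action on Chern numbers}

\begin{definition}\label{DOmega}
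For $f\in\Gamma$, set
\[
\Theta(z)f=q(z)\,q(-pz)\,f\bigl(u_n-2(1-p^{-n})z^{-n}\bigr).
\]
Let $\Theta f$ be the coefficient of $z^0$ in this series, and define
\[
\Omega=\frac{p+1}{2(p-1)}\,(\Theta-1).
\]
\end{definition}

The operators $\Theta$ and $\Omega$ preserve the grading of $\Gamma$. Write $[g]=1+p+\dots+p^{g-1}$.

\begin{proposition}\label{Ppush}
For all $f\in\Gamma_d$,
\[
\int_{[Y]^{\rm vir}}f(u_n')=p^{d}\int_B\bigl([g]\,f-p^{-1}\Omega f\bigr)(E).
\]
\end{proposition}

\begin{proof}
We use the following formula twice. Let $G$ be a bundle with Chern roots $a_1,\dots,a_r$, and let $a$ be the first Chern class of the tautological line on the bundle of lines in $G$. Then the pushforward of a polynomial $\psi(a)$ is
\begin{equation}\label{Eloc}
\sum_{i=1}^r\frac{\psi(a_i)}{\prod_{j\ne i}(a_j-a_i)}.
\end{equation}
By \eqref{EHN}, the left side of the proposition equals
\[
\int_{P'}\epsilon\cdot(-y-x)\cdot f(u_n'),\qquad\text{where }\epsilon=c_{g-1}\bigl(S^\vee\otimes\Fr^*(E/S)\bigr).
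\]

\smallskip
\noindent{\bf Pushforward to $P$.}
Substituting $y=-px$ in \eqref{Euprime} gives $p^nu_n(E)$.
Substituting $y=px$ gives $p^n(u_n(E)-2(1-p^{-n})x^n)$.
Expand
\[
f\bigl(u_n-2(1-p^{-n})x^n\bigr)=\sum_{m\ge0}f_mx^m,\qquad f_m\in\Gamma,\quad f_0=f.
\]
By \eqref{Eloc} and the homogeneity of $f$, the pushforward of $(-y-x)f(u_n')$ to $P$ is
\begin{equation}\label{Estep1}
p^d\Bigl(\frac{p-1}{2p}\,f(E)+\frac{p+1}{2p}\sum_mf_m(E)x^m\Bigr).
\end{equation}

\smallskip
\noindent{\bf Pushforward to $B$.}
Let $x_1,\dots,x_g$ be the Chern roots of $E$. By \eqref{Eloc}, the pushforward of $\epsilon x^m$ is
\[
b_m=\sum_{i=1}^gx_i^m\prod_{j\ne i}\frac{px_j-x_i}{x_j-x_i}.
\]
Decomposition into partial fractions in $z$ gives
\[
\prod_{j=1}^g\frac{1-px_jz}{1-x_jz}=p^g+(1-p)\sum_{m\ge0}b_mz^m.
\]
Since $c(E)c(E^\vee)=1$, the left side is the value of $q(z)q(-pz)$ at $E$. Hence $b_0=[g]$ and
\[
\sum_mf_m(E)\,b_m=\frac{(p^gf-\Theta f)(E)}{p-1}=\Bigl([g]f-\frac{2}{p+1}\Omega f\Bigr)(E).
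\]
Multiplying \eqref{Estep1} by $\epsilon$ and pushing forward now gives the result.
\end{proof}

\begin{proposition}\label{Peigen}
For every strict partition $\nu$,
\[
\Omega\,Q_\nu=\Bigl(\sum_j\bigl(p^{\nu_j}-p^{-\nu_j}\bigr)\Bigr)Q_\nu.
\]
These eigenvalues are pairwise distinct.
\end{proposition}

The proof involves no geometry and is given in Section~\ref{Somega}.

\section{The class of an isogeny leaf}\label{Sleaf}

In this section, $\xi$ is a non-supersingular polygon and $d=i(\xi)$.
We first find the Chern numbers of the Hodge bundle on an isogeny leaf, up to a scalar.
We then show that they determine the intersection numbers of the leaf with all algebraic cycles.

\subsection{Chern numbers}

\begin{proposition}\label{Pchern}
There is a strict partition $\mu=\mu(\xi)$ of $d$, with all parts less than $g$, such that for every isogeny leaf $L\subset W_\xi$,
\[
\int_LQ_\mu(E)>0,\qquad\text{and}\qquad\int_LQ_\nu(E)=0\ \text{ for all strict partitions $\nu\ne\mu$ of $d$}.
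\]
\end{proposition}

\begin{proof}
By Lemma~\ref{Lleaves}, it suffices to treat one leaf $L$. Define a linear form $I$ on $\Gamma_d$ by $I(f)=\int_Lf(E)$.
Let $B$ be an irreducible component of the preimage of $L$ in a fine moduli space with prime-to-$p$ level structure.
It is projective of dimension $d$. We apply Section~\ref{Scorr} to the universal family over $B$.

Write $[Y]^{\rm vir}=\sum_jm_j[Y_j]$, where the $Y_j$ are irreducible closed subvarieties of $Y$ of dimension $d$.
The restriction of $X'$ to $Y_j^\perf$ descends to a finite purely inseparable cover $Y_j'$ of $Y_j$, and it defines a morphism $Y_j'\to\CA$.
The image of this morphism is complete. It lies in $W_\xi$ because $X'$ is isogenous to $X$.
By Lemma~\ref{Lleaves}, the image either has dimension less than $d$ or is an isogeny leaf.
In both cases, Proposition~\ref{Pisog} and Lemma~\ref{Lleaves} show that the linear form
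\[
f\mapsto\int_{Y_j}f(u_n')=\int_{Y_j}f(E')
\]
is a multiple of $I$.

By Proposition~\ref{Ppush}, it follows that $I\circ\Omega$ is a multiple of $I$.
By Proposition~\ref{Peigen}, there is at most one strict partition $\mu$ with $I(Q_\mu)\ne0$.
Now $I(q_1^d)>0$, since $\lambda_1$ is ample on $L$, and $q_1^d$ is a positive combination of the $Q_\nu$.
So $\mu$ exists and $I(Q_\mu)>0$. Its parts are less than $g$ by Lemma~\ref{Ldual}.
\end{proof}

\subsection{Averaging over a Hecke correspondence}

Let $\gamma={\rm diag}(\ell I_g,\ell^{-1}I_g)\in\Sp_{2g}(\QQ)$.
The associated Hecke correspondence is given by two finite \'etale morphisms $a,b\colon\CA'\to\CA_g$ over $\ZZ[1/\ell]$, of the same degree $\delta$.
The two pullbacks of the universal abelian scheme are related by an $\ell$-power quasi-isogeny, so $a^*E\simeq b^*E$.
Let
\[
\tau=\delta^{-1}a_*b^*
\]
be the resulting operator on cohomology. Then $\tau(1)=1$, and $\tau(\alpha\beta)=\tau(\alpha)\beta$ if $\beta$ is tautological.

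\begin{lemma}\label{Lavg}
For each $m$, there is a polynomial $h$ with $h(1)=1$ such that $h(\tau)\alpha$ is tautological for every pure class $\alpha\in H^m(\CA)$.
\end{lemma}

\begin{proof}
The boundary of $\overline{\CA}_g$ is a relative normal crossings divisor over $\ZZ$.
So specialization identifies the cohomology of $\CA$ and of $\overline{\CA}$ with that of the complex fibers, compatibly with restriction, with the $\lambda_j$ and with $\tau$.
We may therefore work over $\CC$.

Let $\CA_g^*$ be the Satake compactification.
By the decomposition theorem for $\overline{\CA}_g\to\CA_g^*$, every pure class lies in the image of $IH^m(\CA_g^*)$.
By Zucker's conjecture, proved in \cite{Lo,SS}, this group is the $L^2$-cohomology of $\CA_g(\CC)$.
So every pure class is represented by an element of the finite dimensional space $\mathcal H$ of square integrable harmonic $m$-forms.

The operator $\tau$ acts on $\mathcal H$, because $a$ and $b$ are local isometries. For $\omega,\omega'\in\mathcal H$,
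\[
\langle\tau\omega,\omega'\rangle=\delta^{-1}\langle b^*\omega,a^*\omega'\rangle,\qquad\|a^*\omega\|^2=\|b^*\omega\|^2=\delta\|\omega\|^2.
\]
Thus $\tau$ has norm at most $1$, and so it has no non-trivial Jordan block with eigenvalue $1$.
Hence there is a polynomial $h$ with $h(1)=1$ such that $h(\tau)$ maps $\mathcal H$ into the kernel of $\tau-1$.

If $\tau\omega=\omega$, then $a^*\omega=b^*\omega$, by the case of equality in the Cauchy--Schwarz inequality.
So the pullback of $\omega$ to the Siegel space $\hh_g$ is invariant under $\gamma$ and $\Sp_{2g}(\ZZ)$.
The group which these generate contains the $\ZZ[1/\ell]$-points of the unipotent radicals of two opposite Siegel parabolic subgroups, so it is dense in $\Sp_{2g}(\RR)$.
Therefore $\omega$ is $\Sp_{2g}(\RR)$-invariant.
The algebra of invariant forms on $\hh_g$ is isomorphic to $H^*(\LG)$ and is generated by the Chern forms of $E$. So the class of $\omega$ is tautological.
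\end{proof}

\subsection{A first main result}

\begin{theorem}\label{Tclass}
Let $\xi$ be a non-supersingular symmetric Newton polygon and let $\mu=\mu(\xi)$ be as in Proposition~\ref{Pchern}.
For every isogeny leaf $L\subset W_\xi$, there is a rational number $\kappa>0$ such that
\begin{equation}\label{Eclass}
\int_L\alpha=\kappa\int_{V_0}\alpha\cdot Q_{\mu^\vee}(E)
\end{equation}
for all pure classes $\alpha\in H^{2i(\xi)}(\CA)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{Pchern} and Lemma~\ref{Ldual}, we can choose $\kappa>0$ so that \eqref{Eclass} holds for all tautological $\alpha$.
By Lemma~\ref{Lavg}, it remains to show that neither side of \eqref{Eclass} changes when $\alpha\in H^{2d}(\CA)$ is replaced by $\tau\alpha$.

For a cycle $\Lambda$ with complete support, the integral of $\tau\alpha$ over $\Lambda$ equals the integral of $\alpha$ over $\delta^{-1}b_*a^*\Lambda$.
The components of $b_*a^*[L]$ are complete subvarieties of $W_\xi$ of dimension $d$.
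By Lemma~\ref{Lleaves}, the form $\alpha\mapsto\int_L\tau\alpha$ is a multiple of $\int_L$.
Taking $\alpha=\lambda_1^d$ shows that the factor is $1$.

For the right side, $a^*[V_0]=b^*[V_0]$, because the $p$-rank is an isogeny invariant and $a,b$ are \'etale.
So $\delta^{-1}b_*a^*[V_0]=[V_0]$.
Since $\tau$ commutes with multiplication by $Q_{\mu^\vee}(E)$, the proof is complete.
\end{proof}

\section{The operator $\Omega$ and Schur $Q$-functions}\label{Somega}

This section contains the proof of Proposition~\ref{Peigen}.
It is a commutator calculation of a kind which is standard for the vertex operators of \cite{DJKM,Ji}.

\begin{lemma}\label{Lcomm}
For all $m\in\ZZ$, we have $\Omega\varphi_m-\varphi_m\Omega=(p^m-p^{-m})\varphi_m$.
\end{lemma}

\begin{proof}
Fix $f\in\Gamma$ and set
\[
\Psi(z,w)=q(z)\,q(-pz)\,q(w)\,f\bigl(u_n-2(1-p^{-n})z^{-n}-2w^{-n}\bigr).
\]
This series has only finitely many terms of each total degree in $z$ and $w$.
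It can therefore be multiplied by any two-sided formal series in $s=w/z$.

Recall that $\exp\bigl(2\sum_{n\text{ odd}}s^n/n\bigr)=(1+s)/(1-s)$. Consider the rational function
\[
\rho(s)=\frac{(1-s)(p+s)}{(1+s)(p-s)}.
\]
The substitution defining $\Theta(z)$ multiplies $q(w)$ by
\[
\rho_0(s)=\exp\Bigl(-2\sum_{n\text{ odd}}(1-p^{-n})\frac{s^n}{n}\Bigr),
\]
which is the expansion of $\rho$ at $s=0$.
The substitution defining $\varphi(w)$ multiplies $q(z)q(-pz)$ by
\[
\rho_\infty(s)=\exp\Bigl(-2\sum_{n\text{ odd}}(1-p^{n})\frac{s^{-n}}{n}\Bigr),
\]
which is the expansion of $\rho$ at $s=\infty$. Hence
\begin{equation}\label{Ecomm}
\Theta(z)\varphi(w)f-\varphi(w)\Theta(z)f=\bigl(\rho_0(s)-\rho_\infty(s)\bigr)\Psi(z,w).
\end{equation}

Let $r=2(p-1)/(p+1)$. Then
\[
\rho(s)=1+\frac{r}{1+s}-\frac{r}{1-s/p},
\]
and so
\[
\rho_0(s)-\rho_\infty(s)=r\sum_{j\in\ZZ}(-s)^j-r\sum_{j\in\ZZ}(s/p)^j.
\]
Taking the coefficient of $z^0$ in \eqref{Ecomm} gives
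\[
\Theta\varphi(w)f-\varphi(w)\Theta f=r\bigl(\Psi(-w,w)-\Psi(w/p,w)\bigr).
\]
Since $q(w)q(-w)=1$ and $n$ is odd, we have $\Psi(-w,w)=\varphi(pw)f$ and $\Psi(w/p,w)=\varphi(w/p)f$.
As $\Omega=r^{-1}(\Theta-1)$, the lemma follows by taking the coefficient of $w^m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Peigen}]
We have $\Omega(1)=0$. So the formula for $\Omega Q_\nu$ follows from \eqref{EQ} and Lemma~\ref{Lcomm}.
For $m\ge1$,
\[
\sum_{j=1}^{m-1}(p^j-p^{-j})\le p^m-2<p^m-p^{-m}.
\]
Thus the sums of the numbers $p^j-p^{-j}$ over distinct finite sets of positive integers $j$ are distinct.
\end{proof}

\section{Hodge generic subvarieties and isogeny classes}\label{Sgeneric}

In this section, we evaluate \eqref{Eclass} on the reduction of a subvariety defined in characteristic $0$.

\begin{notation}\label{NZ}
Fix a place of $\Qb$ above $p$ and an embedding of its residue field $\Fb$ into $k$.
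Let $Z\subset\CA_g\otimes\Qb$ be closed and irreducible of codimension $e$, and let $\overline Z$ be its closure in $\overline{\CA}_g\otimes\Qb$.
Choose a number field over which $Z$ is defined, and let $\mathcal O$ be its valuation ring at the given place.
The \emph{reduction} $Z_p\subset\CA$ is the fiber over $k$ of the closure of $Z$ in $\CA_g\otimes\mathcal O$.
\end{notation}

\subsection{Positivity in characteristic $0$}

Let $\pi\colon\hh_g\to\CA_g(\CC)$ be the uniformization. We view $\hh_g$ as an open subset of $\LG$, so that $\pi^*E$ is the restriction of $\mathcal S$.
We use the following special case of the Ax--Schanuel theorem of Mok, Pila and Tsimerman.

\begin{theorem}[{\cite[Theorem 1.1]{MPT}}]\label{TAS}
Let $\Sigma\subset\LG$ and $Z\subset\CA_g\otimes\CC$ be irreducible algebraic subvarieties with $\dim\Sigma+\dim Z=\dim\LG$.
Every positive dimensional irreducible component of $\Sigma\cap\pi^{-1}(Z)$ maps into a proper weakly special subvariety of $\CA_g$.
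\end{theorem}

\begin{proposition}\label{Ppositive}
Suppose $Z$ is Hodge generic. If $\nu$ is a strict partition of $\dim Z$ with $\nu_1\le g$, then $\int_{\overline Z}Q_\nu(E)>0$.
\end{proposition}

\begin{proof}
Let $\omega$ be the $\Sp_{2g}(\RR)$-invariant form on $\hh_g$ obtained by evaluating $Q_\nu$ on the curvature of the Hodge metric.
The integral of $\omega$ over the smooth locus of $Z(\CC)$ converges and equals $\int_{\overline Z}Q_\nu(E)$; see \cite{Mu} and \cite[Section 5]{CKS}.
Let $\Sigma\subset\LG$ be a Schubert variety of class $\sigma_\nu$. It has dimension $e$. Write $G=\Sp_{2g}(\CC)$.

\smallskip
\noindent{\bf Claim.}
\emph{Let $o\in\hh_g$ and let $\Lambda$ be a complex subspace of dimension $|\nu|$ of the tangent space at $o$. Then $\omega|_\Lambda\ge0$. The inequality is strict if some $G$-translate of $\Sigma$ has $o$ as a smooth point and is transversal to $\Lambda$ there.}

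\smallskip
Let $G_c\subset G$ be the compact real form which contains the stabilizer ${\rm U}(g)$ of $o$ in $\Sp_{2g}(\RR)$.
At the point $o$, the curvature of $\mathcal S$ for the Hodge metric is the negative of its curvature for the $G_c$-invariant metric.
So $\omega$ agrees at $o$ with the $G_c$-invariant form $\omega_c$ on $\LG$ of class $Q_\nu(\mathcal S^\vee)=\sigma_\nu$.

A cohomology class on $\LG$ contains only one invariant form. Hence $\omega_c$ is the average, over $u\in G_c$, of the currents of integration on $u\Sigma$.
Equivalently, it is the integral of the Haar form of $G_c$ along the fibers of the submersion $G_c\times\Sigma^{\rm sm}\to\LG$.
Thus $\omega_c|_\Lambda$ is the integral of a continuous density on the set of pairs $(u,s)$ with $us=o$.
This density is non-negative, since complex subspaces intersect positively. It is positive exactly where $\Lambda$ is transversal to $u\Sigma$.

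The group $G_c$ is transitive on $\LG$. So each $G$-translate of $\Sigma$ through $o$ is the image of a $G_c$-translate through $o$ under the stabilizer of $o$ in $G$.
This stabilizer acts on the tangent space through ${\rm GL}_g(\CC)$, in which ${\rm U}(g)$ is Zariski dense.
Hence, if some $G$-translate is transversal to $\Lambda$, then so is some $G_c$-translate. This proves the claim.

\smallskip
\noindent{\bf A transversal translate.}
It now suffices to find one point where a $G$-translate of $\Sigma$ meets $\pi^{-1}(Z)$ transversally.
Let $Z'$ be the smooth locus of $\pi^{-1}(Z)$.
There are only countably many special subvarieties, so we can choose $o\in Z'$ such that $\pi(o)$ lies on no proper special subvariety.
Since ${\rm PGSp}_{2g}$ is simple, the only weakly special subvarieties through $\pi(o)$ are the point itself and $\CA_g$.
Choose $\gamma_0\in G$ and $s_0\in\Sigma^{\rm sm}$ with $\gamma_0s_0=o$.
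By Theorem~\ref{TAS}, the point $o$ is isolated in $\gamma_0\Sigma\cap Z'$.

The set of pairs $(\gamma,s)\in G\times\Sigma^{\rm sm}$ with $\gamma s\in Z'$ is a complex manifold of dimension $\dim G$.
The point $(\gamma_0,s_0)$ is isolated in its fiber over $G$.
So the projection to $G$ is finite near this point, and it is a local isomorphism at some nearby point $(\gamma,s)$.
This means that $\gamma\Sigma$ is transversal to $Z'$ at $\gamma s$.
\end{proof}

\subsection{The second main result}

\begin{theorem}\label{Tmain}
With Notation~\ref{NZ}, suppose that $Z$ is Hodge generic.
Let $\xi$ be a non-supersingular symmetric Newton polygon with $e\le i(\xi)$. Then:
\begin{enumerate}
\item $Z_p$ meets every isogeny leaf in $W_\xi$;
\item every abelian variety $A$ over $k$ with Newton polygon $\xi$ is isogenous to a member of $Z_p(k)$;
\item if $k=\Fb$ and $Z^\circ\subset Z$ is open and dense, then every such $A$ is isogenous to the reduction of a member of $Z^\circ(\Qb)$.
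\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $L\subset W_\xi$ be an isogeny leaf, let $d=i(\xi)$ and let $\mu=\mu(\xi)$.
Set $\beta=\lambda_1^{d-e}\,Q_{\mu^\vee}(E)$. By Theorem~\ref{Tclass},
\[
\int_L\cl(Z_p)\,\lambda_1^{d-e}=\kappa\int_{V_0}\cl(Z_p)\,\beta.
\]

Let $\overline Z_p$ be the fiber over $k$ of the closure of $Z$ in $\overline{\CA}_g\otimes\mathcal O$.
It may have components in the boundary, but $V_0$ is disjoint from the boundary.
Since $V_0$ has class $v\lambda_g$ on $\overline{\CA}$,
\[
\int_{V_0}\cl(Z_p)\,\beta=\int_{V_0}\cl(\overline Z_p)\,\beta=v\int_{\overline Z_p}\lambda_g\,\beta=v\int_{\overline Z}\lambda_g\,\beta.
\]
The last equality holds because the closure of $Z$ is proper and flat over $\mathcal O$.

The class $\lambda_g\beta$ corresponds to $\sigma_1^{d-e}\sigma_{(g,\mu^\vee)}\in H^*(\LG)$.
This is the class of a Schubert variety of dimension $d$ cut by $d-e$ hyperplanes.
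So it is a non-zero combination of Schubert classes with non-negative coefficients.
By Proposition~\ref{Ppositive}, the last integral is positive.
Hence $\cl(Z_p)$ does not vanish on $L$, and so $L$ meets $Z_p$.

(2) The abelian variety $A$ is isogenous to a principally polarized one, which lies on an isogeny leaf in $W_\xi$. Now apply (1).

(3) The closure of $Z$ is flat and of finite type over $\mathcal O$. So every closed point of its special fiber is the specialization of a $\Qb$-point of any given dense open subset of its generic fiber.
\end{proof}

\subsection{Sharpness of the bound}\label{Ssharp}

\begin{proposition}\label{Psharp}
Let $\xi$ be non-supersingular and let $Z'\subset\CA$ be closed. Suppose that $Z'\cap W_\xi$ has codimension greater than $i(\xi)$ in $W_\xi$.
Then, over some algebraically closed extension $k'$ of $k$, there is an abelian variety with Newton polygon $\xi$ which is isogenous to no member of $Z'(k')$.
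\end{proposition}

\begin{proof}
Let $C\subset W_\xi$ be a central leaf and let $A$ be its geometric generic fiber.
By Theorem~\ref{TChai}, ${\rm End}(A)=\ZZ$.
So an isogeny from $A$ to a member of $Z'$ would multiply the polarization by some integer $m$.

The stack of isogenies with multiplier $m$ between principally polarized abelian varieties is proper over both source and target.
Let $R$ be the intersection of its image with $C\times(Z'\cap W_\xi)$. By assumption, $R$ dominates $C$.
Since $C$ is closed in $W_\xi$, the fibers of $R\to Z'\cap W_\xi$ are complete. They are therefore finite, by Theorem~\ref{TOort}(2).
Hence $c(\xi)\le\dim R\le\dim(Z'\cap W_\xi)$, which contradicts the hypothesis.
\end{proof}

\begin{remark}
For every $p$ and every non-supersingular $\xi$, Proposition~\ref{Psharp} applies to the reduction of some Hodge generic $Z$ of codimension $i(\xi)+1$.
To see this, fix a Hodge generic point of $\CA_g(\Qb)$ and a projective embedding of the Satake compactification over $\ZZ$.
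Choose successively $i(\xi)+1$ hypersurfaces of large degree through this point, so that they intersect properly on the generic fiber and their reductions intersect properly on $W_\xi$.
This is possible since $\dim W_\xi>i(\xi)$. Take for $Z$ a component of their intersection which contains the given point.
\end{remark}

\section{Applications}\label{Sapp}

\subsection{Jacobians of smooth curves}

The closure of the Torelli locus contains products of Jacobians, so Theorem~\ref{Tmain} does not directly produce a smooth curve when $A$ is not simple.
To find one, we apply the theorem at the generic point of a Hecke orbit.

Let $\CM_g^{c}$ be the moduli space of stable curves of compact type.
For a closed irreducible subvariety $\CY\subset\CM_g^{c}\otimes\Qb$, define $\CY_p\subset\CM_g^c\otimes k$ as in Notation~\ref{NZ}.

\begin{corollary}\label{Csmooth}
Let $\CY\subset\CM_g^{c}\otimes\Qb$ be closed and irreducible, with smooth generic member and with monodromy group Zariski dense in $\Sp_{2g}$.
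Let $A$ be a non-supersingular abelian variety of dimension $g$ over $k$, with Newton polygon $\xi$. If
\[
\tfrac12g(g+1)-\dim\CY\le i(\xi),
\]
then $A$ is isogenous to the Jacobians of infinitely many pairwise non-isomorphic smooth curves in $\CY_p(k)$.
\end{corollary}

\begin{proof}
The Torelli morphism $\CM_g^c\to\CA_g$ is proper over $\ZZ$.
So the image $Z$ of $\CY$ is closed, and $Z_p$ is the image of $\CY_p$.
By hypothesis, $Z$ is Hodge generic of codimension at most $i(\xi)$.

Choose a point of $\CA_{g,N}(k)$ whose abelian variety is isogenous to $A$, with $N$ as in Theorem~\ref{TChai}.
Let $O$ be its orbit under the Hecke correspondences given by $\Sp_{2g}(\QQ_\ell)$.
Let $H$ be the smooth locus of the closure of $O$ in the stratum with Newton polygon $\xi$.
Then $H$ is stable under these correspondences, and each component of $H$ meets $O$.
By Theorem~\ref{TChai}, the scheme $H$ is irreducible. Its geometric generic fiber $A'$ is simple and is not isogenous to an abelian variety defined over $k$.

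Apply Theorem~\ref{Tmain}(2) over an algebraic closure of the function field of $H$.
It shows that $A'$ is isogenous to the Jacobian of a curve in $\CY_p$.
This curve is smooth, because a singular stable curve of compact type has a decomposable Jacobian.

The curve and the isogeny spread out over an irreducible finite cover $H'$ of a dense open subset of $H$.
The resulting morphism $H'\to\CM_g\otimes k$ is not constant.
The points of $H'$ above $O$ are dense, so they give infinitely many non-isomorphic smooth curves in $\CY_p(k)$.
The Jacobian of each of these is isogenous to $A$.
\end{proof}

\begin{corollary}\label{Cjac}
Let $A$ be an abelian variety over $k$ whose Newton polygon $\xi$ appears in the following table.
Then $A$ is isogenous to the Jacobians of infinitely many pairwise non-isomorphic smooth curves of the indicated type.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|c|}
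\hline
$g$ & Newton polygon $\xi$ & $i(\xi)$ & type of curve & $\codim Z$\\
\hline
$3$ & $\ord\oplus\sss^2$, \ $(1/3,2/3)$ & $1$ & hyperelliptic & $1$\\
\hline
$4$ & $\ord^2\oplus\sss^2$, \ $\ord\oplus(1/3,2/3)$, \ $(1/4,3/4)$ & $1$ & any & $1$\\
\hline
$4$ & $\ord\oplus\sss^3$, \ $(1/3,2/3)\oplus\sss$ & $2$ & any & $1$\\
\hline
$5$ & $\ord\oplus\sss^4$, \ $(1/3,2/3)\oplus\sss^2$, \ $(2/5,3/5)$ & $4$ & gonality $\le3$ & $4$\\
\hline
$6$ & $\ord\oplus\sss^5$, \ $(1/3,2/3)\oplus\sss^3$, \ $(2/5,3/5)\oplus\sss$ & $6$ & any & $6$\\
\hline
\end{tabular}
\end{center}
\end{corollary}

\begin{proof}
The values of $i(\xi)$ follow from \eqref{Edim}.
Let $\CY$ be the closure of the hyperelliptic locus, the closure of the trigonal locus, or all of $\CM_g^c\otimes\Qb$.
These are irreducible, of dimensions $2g-1$, $2g+1$ and $3g-3$ respectively.
Each contains the hyperelliptic locus, whose monodromy group has finite index in $\Sp_{2g}(\ZZ)$ by \cite{AC}.
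So Corollary~\ref{Csmooth} applies.
The curves it produces have the stated type, since gonality does not increase under specialization of smooth curves.
\end{proof}

Supersingular curves of genus $4$ exist in every characteristic \cite{KHS}.
Together with Corollary~\ref{Cjac}, this shows that every abelian fourfold of $p$-rank at most $2$ is isogenous to the Jacobian of a smooth curve, as predicted over $\Fb$ by the conjecture in \cite{ST18}.

\begin{remark}
For $g\ge4$, the eleven polygons in the table are the only non-supersingular ones for which $i(\xi)$ is at least the codimension $(g-2)(g-3)/2$ of the Torelli locus.
Indeed, a non-supersingular polygon has $\xi(g)\le(g-1)/2$. By convexity, $i(\xi)\le\sum_{j=1}^g\xi(j)\le(g^2-1)/4$, which is too small when $g\ge9$.
For $g\le8$, one evaluates \eqref{Edim} on the finitely many polygons. The largest non-supersingular values for $g=7$ and $g=8$ are $9$ and $12$, while the codimensions are $10$ and $15$.
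We do not claim that the conclusion of Corollary~\ref{Cjac} fails for every other polygon, since the Torelli locus need not meet $W_\xi$ in the expected dimension.
\end{remark}

\subsection{Prym varieties}

\begin{corollary}
Let $A$ be a non-supersingular abelian variety of dimension $g$ over $\Fb$, with Newton polygon $\xi$.
Suppose that $g=6$ and $i(\xi)\ge3$, or $g=7$ and $i(\xi)\ge7$, or $g=8$ and $i(\xi)\ge12$.
Then $A$ is isogenous to the reduction of the Prym variety of an \'etale double cover of a smooth curve of genus $g+1$ over $\Qb$.
\end{corollary}

\begin{proof}
For $g\ge5$, the locus of Prym varieties is irreducible of dimension $3g$, and its closure contains the Torelli locus \cite{Be}.
So its closure is Hodge generic. It has codimension $3$, $7$ and $12$ when $g=6$, $7$ and $8$. Apply Theorem~\ref{Tmain}(3).
\end{proof}

For example, this applies to the polygons $(1/3,2/3)^2$, $(3/7,4/7)$ and $\ord\oplus\sss^7$, for which $i(\xi)$ equals $5$, $9$ and $12$ respectively.

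\begin{thebibliography}{99}

\bibitem{AC} N. A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. \textbf{54} (1979), 318--327.

\bibitem{BKU} G. Baldi, B. Klingler, and E. Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. \textbf{235} (2024), 441--487.

\bibitem{Be} A. Beauville, \emph{Prym varieties and the Schottky problem}, Invent. Math. \textbf{41} (1977), 149--196.

\bibitem{CMOP} S. Canning, S. Molcho, D. Oprea, and R. Pandharipande, \emph{Tautological projection for cycles on the moduli space of abelian varieties}, preprint, 2024.

\bibitem{CKS} E. Cattani, A. Kaplan, and W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. \textbf{123} (1986), 457--535.

\bibitem{Ch} C.-L. Chai, \emph{Monodromy of Hecke-invariant subvarieties}, Pure Appl. Math. Q. \textbf{1} (2005), 291--303.

\bibitem{CO11} C.-L. Chai and F. Oort, \emph{Monodromy and irreducibility of leaves}, Ann. of Math. \textbf{173} (2011), 1359--1396.

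\bibitem{CO12} C.-L. Chai and F. Oort, \emph{Abelian varieties isogenous to a Jacobian}, Ann. of Math. \textbf{176} (2012), 589--635.

\bibitem{DJKM} E. Date, M. Jimbo, M. Kashiwara, and T. Miwa, \emph{Transformation groups for soliton equations IV}, Phys. D \textbf{4} (1982), 343--365.

\bibitem{EG} T. Ekedahl and G. van der Geer, \emph{Cycle classes of the E-O stratification on the moduli of abelian varieties}, Algebra, Arithmetic, and Geometry, Vol. I, Progr. Math. 269, Birkh\"auser, 2009, 567--636.

\bibitem{ES} S. Eterovi\'c and T. Scanlon, \emph{Likely intersections}, preprint, 2022.

\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem{Fu} W. Fulton, \emph{Intersection theory}, second ed., Springer, 1998.

\bibitem{vdG} G. van der Geer, \emph{Cycles on the moduli space of abelian varieties}, Moduli of Curves and Abelian Varieties, Aspects Math. E33, Vieweg, 1999, 65--89.

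\bibitem{GH} G. van der Geer and S. Harashita, \emph{The cycle class of the supersingular locus of principally polarized abelian varieties}, preprint, 2023.

\bibitem{Ji} N. Jing, \emph{Vertex operators, symmetric functions, and the spin group $\Gamma_n$}, J. Algebra \textbf{138} (1991), 340--398.

\bibitem{KU} N. Khelifa and D. Urbanik, \emph{Existence and density of typical Hodge loci}, preprint, 2023.

\bibitem{KHS} M. Kudo, S. Harashita, and H. Senda, \emph{The existence of supersingular curves of genus 4 in arbitrary characteristic}, Res. Number Theory \textbf{6} (2020), Paper No. 44.

\bibitem{La} E. Lau, \emph{Smoothness of the truncated display functor}, J. Amer. Math. Soc. \textbf{26} (2013), 129--165.

\bibitem{Lo} E. Looijenga, \emph{$L^2$-cohomology of locally symmetric varieties}, Compositio Math. \textbf{67} (1988), 3--20.

\bibitem{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, second ed., Oxford University Press, 1995.

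\bibitem{MZ} D. Masser and U. Zannier, \emph{Abelian varieties isogenous to no Jacobian}, Ann. of Math. \textbf{191} (2020), 635--674.

\bibitem{MPT} N. Mok, J. Pila, and J. Tsimerman, \emph{Ax--Schanuel for Shimura varieties}, Ann. of Math. \textbf{189} (2019), 945--978.

\bibitem{Mu} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. \textbf{42} (1977), 239--272.

\bibitem{Oo91} F. Oort, \emph{Hyperelliptic supersingular curves}, Arithmetic Algebraic Geometry (Texel, 1989), Progr. Math. 89, Birkh\"auser, 1991, 247--284.

\bibitem{Oo01a} F. Oort, \emph{A stratification of a moduli space of abelian varieties}, Moduli of Abelian Varieties, Progr. Math. 195, Birkh\"auser, 2001, 345--416.

\bibitem{Oo01b} F. Oort, \emph{Newton polygon strata in the moduli space of abelian varieties}, Moduli of Abelian Varieties, Progr. Math. 195, Birkh\"auser, 2001, 417--440.

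\bibitem{Oo04} F. Oort, \emph{Foliations in moduli spaces of abelian varieties}, J. Amer. Math. Soc. \textbf{17} (2004), 267--296.

\bibitem{Oo09} F. Oort, \emph{Foliations in moduli spaces of abelian varieties and dimension of leaves}, Algebra, Arithmetic, and Geometry, Vol. II, Progr. Math. 270, Birkh\"auser, 2009, 465--501.

\bibitem{Pr} P. Pragacz, \emph{Algebro-geometric applications of Schur $S$- and $Q$-polynomials}, Topics in Invariant Theory, Lecture Notes in Math. 1478, Springer, 1991, 130--191.

\bibitem{SS} L. Saper and M. Stern, \emph{$L_2$-cohomology of arithmetic varieties}, Ann. of Math. \textbf{132} (1990), 1--69.

\bibitem{ST18} A. N. Shankar and J. Tsimerman, \emph{Unlikely intersections in finite characteristic}, Forum Math. Sigma \textbf{6} (2018), e13.

\bibitem{ST21} A. N. Shankar and J. Tsimerman, \emph{Abelian varieties not isogenous to Jacobians over global fields}, preprint, 2021.

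\bibitem{TT} S. Tayou and N. Tholozan, \emph{Equidistribution of Hodge loci II}, Compos. Math. \textbf{159} (2023), 1--52.

\bibitem{Ts} J. Tsimerman, \emph{The existence of an abelian variety over $\Qb$ isogenous to no Jacobian}, Ann. of Math. \textbf{176} (2012), 637--650.

\bibitem{UY} D. Urbanik and Z. Yang, \emph{Special loci in the moduli of curves}, arXiv:2610.08382.

\end{thebibliography}

\end{document}
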